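\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\bs}{\boldsymbol}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}

\begin{document}

\title[A Szemer\'{e}di theorem for independent polynomial maps]{A multidimensional Szemer\'{e}di theorem for independent polynomial maps}
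\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\bs{P}_1,\ldots,\bs{P}_k:\Z\to\Z^n$ be nonzero polynomial maps vanishing at $0$, and suppose that the $k$ vector spaces spanned by their coordinates are linearly independent. We prove that every subset of $[N]^n$ of density at least $(\log\log N)^{-c}$ contains a nontrivial configuration
\begin{equation*}
\bs{x},\ \bs{x}+\bs{P}_1(r),\ \ldots,\ \bs{x}+\bs{P}_k(r).
\end{equation*}
The maps may be inhomogeneous, may have equal degrees, and need not point in fixed directions. If no power of $r$ occurs in two of them, density $(\log N)^{-c}$ suffices. Both bounds follow from a ``popular'' theorem with the optimal constant, which rests on an inverse theorem involving many scales at once.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{intro}

Write $[N]=\{1,\ldots,N\}$. By Szemer\'{e}di's theorem \cite{S75}, a set $A\subset[N]$ without nontrivial arithmetic progressions of a given length has size $o(N)$. Gowers \cite{G01} strengthened this to
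\begin{equation*}
|A|=O\left(N(\log\log N)^{-c}\right).
\end{equation*}
Much better bounds are now available, through the work of Kelley and Meka \cite{KM23}, of Leng, Sah, and Sawhney \cite{LSS24}, and a recent preprint of OpenAI \cite{OAI26}.

Bergelson and Leibman \cite{BL96} extended Szemer\'{e}di's theorem to polynomial patterns in every dimension. For $\bs{P}_1,\ldots,\bs{P}_k\in\Z[r]^n$ vanishing at $0$, they showed that a set $A\subset[N]^n$ with no configuration
\begin{equation}\label{config}
\bs{x},\ \bs{x}+\bs{P}_1(r),\ \ldots,\ \bs{x}+\bs{P}_k(r),\qquad r\neq0,
\end{equation}
has size $o(N^n)$. Their proof gives no rate, and finding a reasonable one is a well-known problem of Gowers.

In dimension one, Prendiville \cite{Pre17} obtained a bound for multiples of a single monomial. Peluse and Prendiville \cite{PP24,PP22} treated $x,x+r,x+r^2$. Peluse \cite{Pel20} then proved the bound $O(N(\log\log N)^{-c})$ for all polynomials of distinct degrees, and Shao and Wang \cite{SW25} lowered it to $O(N(\log N)^{-c})$.

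Less is known in higher dimensions. Peluse, Prendiville, and Shao \cite{PPS24} handled $(x,y),(x+r,y),(x,y+r^2)$, and Kravitz, Kuca, and Leng \cite{KKLa} handled certain planar corners with polynomial side length. Using an inverse theorem from \cite{KMPWW}, Guo, Miao, and Zhan \cite{GMZ} proved
\begin{equation*}
|A|=O\left(N^n(\log N)^{-c}\right)
\end{equation*}
when $\bs{P}_i(r)=r^{m_i}\bs{e}_i$ with distinct exponents $m_i$. Their argument needs homogeneity and fixed directions. In \cite[Appendix B]{GMZ} they ask about general polynomials, and single out the configurations
\begin{gather}
(x,y),\ (x+r^2+r,y),\ (x,y+r^3),\label{ex1}\\
(x,y,z),\ (x+r,y+r^2,z),\ (x,y,z+r^3)\label{ex2}
\end{gather}
as cases that their method does not reach.

Over finite fields, degrees and homogeneity play no role, and the relevant hypothesis is linear independence. This was shown by Peluse \cite{Pel19} in dimension one, by Kuca \cite{Kuc24} for fixed directions, and very recently by He and Shao \cite{HS26} for general polynomial maps. In ergodic theory, Frantzikinakis and Kuca \cite{FK25} proved the qualitative result for linearly independent polynomials and commuting transformations. We know of no published bound over the integers that covers all linearly independent families, even when $n=1$.

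This paper gives such a bound in the generality of \cite{HS26}. Let $V_i\subset\mathbb{Q}[r]$ be the span of the $n$ coordinates of $\bs{P}_i$. Following He and Shao, we call $\bs{P}_1,\ldots,\bs{P}_k$ \emph{block independent} if they are nonzero and the sum $V_1+\cdots+V_k$ is direct. They are \emph{jointly intersective} if they have a common zero modulo every positive integer. This holds if they vanish at $0$, and it is necessary for a Szemer\'{e}di theorem, as the sets $W\Z^n$ show. We call the maps \emph{separated} if they are nonzero, vanish at $0$, and no power of $r$ occurs in two of them. Separated maps have both of the previous properties.

\begin{theorem}\label{main}
Let $\bs{P}_1,\ldots,\bs{P}_k\in\Z[r]^n$ be block independent and jointly intersective, and let $N=\min(N_1,\ldots,N_n)$ be sufficiently large. If $A\subset\prod_{1\le l\le n}[N_l]$ contains no configuration \eqref{config} made of $k+1$ distinct points, then
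\begin{equation*}
|A|\le(\log\log N)^{-c}\prod_{1\le l\le n}N_l,
\end{equation*}
where $c=c(\bs{P}_1,\ldots,\bs{P}_k)>0$. If the maps are separated, $\log\log N$ can be replaced by $\log N$.
\end{theorem}

\begin{remark}
We record three special cases.
\begin{enumerate}[(i)]
\item The first bound applies to $\bs{P}_i=P_i\bs{v}_i$ for any linearly independent $P_i\in\Z[r]$ vanishing at $0$ and any nonzero $\bs{v}_i\in\Z^n$.
\item It applies to a generic $k$-tuple of maps of degree $d\ge kn$ vanishing at $0$, because the $kn$ coordinates are then linearly independent.
\item The second bound applies to \eqref{ex1} and \eqref{ex2}. It also contains the bound of \cite{GMZ}.
\end{enumerate}
\end{remark}

Theorem \ref{main} follows from the existence of a popular difference.

\begin{theorem}\label{popular}
Let $\bs{P}_1,\ldots,\bs{P}_k\in\Z[r]^n$ be block independent and jointly intersective. There is $C>0$ such that the following holds. Let $\varepsilon\in(0,1/2)$, let $N_1,\ldots,N_n\ge\exp\exp(\varepsilon^{-C})$, and let $A\subset\prod_l[N_l]$ have density $\mu_A$. Then for some $r\ge1$ the vectors $\bs{0},\bs{P}_1(r),\ldots,\bs{P}_k(r)$ are distinct and
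\begin{equation*}
\left|\left\{\bs{x}\in A:\bs{x}+\bs{P}_1(r),\ldots,\bs{x}+\bs{P}_k(r)\in A\right\}\right|\ge\left(\mu_A^{k+1}-\varepsilon\right)\prod_{1\le l\le n}N_l.
\end{equation*}
If the maps are separated, it suffices that $N_1,\ldots,N_n\ge\exp(\varepsilon^{-C})$.
\end{theorem}

Random sets show that $\mu_A^{k+1}$ cannot be increased. The case $n=1$ reads as follows.

\begin{corollary}\label{onedim}
Let $P_1,\ldots,P_k\in\Z[r]$ be linearly independent and vanish at $0$. If $\varepsilon\in(0,1/2)$, $N\ge\exp\exp(\varepsilon^{-C})$, and $A\subset[N]$ has density $\mu_A$, then for some $r\ge1$,
\begin{equation*}
\left|\left\{x\in A:x+P_1(r),\ldots,x+P_k(r)\in A\right\}\right|\ge\left(\mu_A^{k+1}-\varepsilon\right)N.
\end{equation*}
\end{corollary}

Our proof uses PET induction \cite{Ber87}, the concatenation theorem of Kravitz, Kuca, and Leng \cite{KKLb}, Peluse's degree lowering \cite{Pel19}, and the norm smoothing of Frantzikinakis and Kuca \cite{FK25}, in which norm control is passed back and forth between two functions. The overall scheme is that of \cite{Kuc24,HS26}. As in \cite[Appendix A]{GMZ}, we also lower degrees by passing control back and forth. There are two further ingredients.

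The first deals with an obstacle that has no counterpart in finite fields. Consider $(x,y),(x+r^3,y),(x,y+r^3+r)$ with $r\le M$. If $\xi$ is much smaller than $1/M$, the product of $e(\xi y-\xi x)$, $e(\xi x)$, and $e(-\xi y)$ at these three points is close to $1$. An inverse theorem can therefore detect structure only on intervals of length about $M$. The points move a distance $M^3$, so a function with this structure cannot be removed from the average, and the usual induction breaks down.

We get around this by assuming that the average is large at polynomially many, widely separated scales. The dual function formed from some of the small scales then correlates with the dual function at a larger scale. We read off its structure at the larger scale and continue the induction at the smaller ones, where that structure is strong enough. This is a finitary form, with polynomial losses, of the weak limits of dual functions used by Frantzikinakis \cite{Fra23}.

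The second ingredient is a PET argument in which one function is carried along but never eliminated (Lemma \ref{pet}). It gives control in directions transverse to any invariance that this function already has. This lets us treat vector-valued maps by a single induction on the total amount of invariance.

We expect the bound $(\log N)^{-c}$ to hold for all block independent, jointly intersective maps, but we have not proved it. The second logarithm is the cost of separating the scales.

\textit{The paper has the following structure.} Section \ref{notation} fixes notation. Section \ref{deduction} states the inverse theorem and derives Theorems \ref{popular} and \ref{main} from it. Section \ref{lowering} proves the inverse theorem. Appendix \ref{further} discusses how far the bounds might be improved.

\section{Notation}\label{notation}

We write $[\pm N]=\{-N,\ldots,N\}$, $\mathbb{T}=\mathbb{R}/\Z$, and $e(\theta)=\exp(2\pi i\theta)$. The distance from $\theta$ to the nearest integer is $\|\theta\|$. The symbol $\E$ denotes an average, and $\cC$ denotes complex conjugation. A function is $1$-bounded if its modulus is at most $1$. The constants $C$ and the constants implicit in $O(\cdot)$ and $\lesssim$ may change from line to line. They may depend on the polynomials and on the subgroups of $\Z^m$ under discussion, but on nothing else.

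Throughout, $X$ is a finite abelian group with a homomorphism $\Z^m\to X$. For $x\in X$ and $\bs{v}\in\Z^m$ we write $x+\bs{v}$ for the translate of $x$ by the image of $\bs{v}$. We put $\|f\|_2^2=\E_{x\in X}|f(x)|^2$. For a finite nonempty $H\subset\Z^m$, let
\begin{equation*}
U_Hf(x):=\E_{\bs{v}\in H}f(x+\bs{v}).
\end{equation*}

Let $B\subset\Z^m$. The set $H$ is \emph{$\eta$-invariant under $B$} if $|H\triangle(H+\bs{v})|\le\eta|H|$ for all $\bs{v}\in B$. A function $f$ is \emph{$\eta$-invariant under $B$} if $|f(x+\bs{v})-f(x)|\le\eta$ for all $x\in X$ and $\bs{v}\in B$. If $H$ is $\eta$-invariant under $B$ and $f$ is $1$-bounded, then $U_Hf$ is $\eta$-invariant under $B$.

\section{Proof of Theorem \ref{popular}}\label{deduction}

We begin with a normal form. Choose a basis $(p_j)_{j\in I_i}$ of the abelian group generated by the coordinates of $\bs{P}_i$, where $I_1,\ldots,I_k$ partition $[m]$. We call this the \emph{general case}. For the assertions about separated maps we instead let $(p_j)_{j\in I_i}$ be the monomials $r^{d_j}$ occurring in $\bs{P}_i$, and call this the \emph{monomial case}. In both cases
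\begin{equation}\label{normalform}
\bs{P}_i=\sum_{j\in I_i}p_j\bs{v}_j\quad\text{for some }\bs{v}_j\in\Z^n.
\end{equation}
The $p_j$ are linearly independent and have a common zero modulo every integer. So no integer combination of them is a nonzero constant, and $1,p_1,\ldots,p_m$ are linearly independent. Put
\begin{equation*}
d:=\max_j\deg p_j,\qquad G_i:=\Z^{I_i}\subset\Z^m,\qquad\bs{p}_i:=\sum_{j\in I_i}p_j\bs{e}_j,
\end{equation*}
together with $G_0=\{\bs{0}\}$ and $\bs{p}_0=\bs{0}$.

We now define the scales. As the index $t$ decreases, they become both shorter and more divisible.

\begin{defn}\label{scales}
Fix integers $Q\ge2$ and $T\ge1$, and let $0\le t\le T$.
\begin{enumerate}[(i)]
\item In the general case, put $\sigma=20d$ and
\begin{equation*}
W_t=Q^{\sigma^{T-t}},\quad M_t=Q^{\sigma^{T+1+t}},\quad B_t=W_t\Z^m\cap[\pm M_t^{2d}]^m.
\end{equation*}
Let $0\le\rho_t<W_t$ be a common zero of the $p_j$ modulo $W_t$. A subgroup $K\le\Z^m$ is \emph{admissible} if $\Z^m/K$ is torsion-free. For each such $K$ fix a basis $(\bs{b}_l)$, and put $K[t]=\{W_t\sum_la_l\bs{b}_l:a_l\in[M_t]\}$.
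\item In the monomial case, put $\rho_t=0$ and
\begin{equation*}
W_t=Q^{T-t},\quad M_t=Q^{6(t+1)},\quad B_t=\prod_{j\in[m]}W_t^{d_j}\cdot[\pm QM_t^{d_j}].
\end{equation*}
The \emph{admissible} subgroups are the $K=\Z^J$ with $J\subset[m]$, and $K[t]=\prod_{j\in J}W_t^{d_j}\cdot[M_t^{d_j}]$.
\end{enumerate}
In both cases $R_t:=\rho_t+W_t\cdot[M_t]$, and $K\vee L$ is the smallest admissible subgroup containing $K$ and $L$.
\end{defn}

For $t\ge1$, the definition gives the following description of a vector $\bs{v}\in B_{t-1}$. In the general case,
\begin{equation}\label{Bgen}
\bs{v}\in W_t^{\sigma}\Z^m,\qquad|\bs{v}|_\infty\le M_t^{1/10},
\end{equation}
and moreover $Q\mid W_t$ and $W_t^{2d}\le M_t^{1/10}$. In the monomial case, the $j$-th coordinate of $\bs{v}$ has the form
\begin{equation}\label{Bmon}
W_t^{d_j}b\quad\text{with}\quad Q\mid b,\quad|b|\le Q^{-2}(M_t/Q^2)^{d_j}.
\end{equation}

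\begin{lemma}\label{scaleprops}
Let $K,L$ be admissible and let $Q$ be large.
\begin{enumerate}[(i)]
\item We have $B_0\subset\cdots\subset B_T$, $K[t]\subset K\cap B_t$, and $\bs{p}_i(R_t)\subset G_i\cap B_t$.
\item For $t\ge1$, the sets $K[t]$ and $K[t]+K[t]$ are $O(1/Q)$-invariant under $K\cap B_{t-1}$.
\item If $t\ge1$ and the index of $K+L$ in $K\vee L$ divides $Q$, then
\begin{equation*}
(K\vee L)\cap B_{t-1}\subset(K\cap B_t)+(L\cap B_t).
\end{equation*}
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is immediate. In the monomial case, (ii) follows from \eqref{Bmon}, and (iii) follows by splitting the coordinates. In the general case we use \eqref{Bgen}. If $\bs{v}\in K\cap B_{t-1}$, then $\bs{v}/W_t$ lies in $K$ and has coordinates $O(M_t^{1/10})$ in the chosen basis. This gives (ii). If $\bs{v}\in(K\vee L)\cap B_{t-1}$, then $\bs{v}/W_t\in Q(K\vee L)\subset K+L$. So $\bs{v}$ is the sum of a vector in $W_tK$ and a vector in $W_tL$, both of size $O(|\bs{v}|_\infty)$. This gives (iii).
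\end{proof}

The counting operator at scale $t$ is
\begin{equation*}
\Lambda_t(f_0,\ldots,f_k):=\E_{x\in X}\E_{r\in R_t}f_0(x)\prod_{1\le i\le k}f_i(x+\bs{p}_i(r)).
\end{equation*}
Here is our inverse theorem. Its constant does not depend on $X$, $Q$, or $T$.

\begin{theorem}\label{inverse}
There is $C>0$ such that the following holds. Let $\delta\in(0,1/2)$ and $0<\eta\le\delta^C$, and let $Q$ be a multiple of $\lfloor1/\eta\rfloor!$. Let $f_0,\ldots,f_k:X\to\mathbb{C}$ be $1$-bounded, and suppose that
\begin{equation*}
|\Lambda_t(f_0,\ldots,f_k)|\ge\delta
\end{equation*}
for all $t$ in a set $\cT\subset[T]$ of size at least $1/\eta$. Then for all $1\le i\le k$ and $0\le\tau<\min\cT$,
\begin{equation*}
\left\|U_{G_i[\tau]}f_i\right\|_2^2\ge\delta^C.
\end{equation*}
\end{theorem}

We prove it in Section \ref{lowering}. To bound the main term we use the next lemma, whose proof adapts an argument in \cite{HS26}.

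\begin{lemma}\label{holder}
Let $A\subset X$ have density $\mu$, let $H_1,\ldots,H_k\subset\Z^m$ be finite and nonempty, and put $F_i=U_{-H_i}U_{H_i}1_A$. Then
\begin{equation*}
\E_x1_A(x)\prod_{1\le i\le k}F_i(x)\ge\mu^{k+1}.
\end{equation*}
\end{lemma}

\begin{proof}
Put $g=U_{H_i}1_A$. If $x\in A$ and $\bs{v}\in H_i$, then $g(x-\bs{v})>0$. By convexity, $1/F_i(x)\le\E_{\bs{v}\in H_i}1/g(x-\bs{v})$. With the convention $0/0=0$, we get
\begin{equation*}
\E_x\frac{1_A(x)}{F_i(x)}\le\E_x\E_{\bs{v}\in H_i}\frac{1_A(x+\bs{v})}{g(x)}\le1.
\end{equation*}
H\"older's inequality gives $\mu^{k+1}\le\E(1_A\prod_iF_i)\prod_i\E(1_A/F_i)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{popular}]
Identify $\prod_l[N_l]$ with $X=\prod_l\Z/N_l\Z$. Map $\Z^m$ to $X$ by $\bs{e}_j\mapsto\bs{v}_j$, so that $\bs{p}_i(r)$ acts as $\bs{P}_i(r)$ by \eqref{normalform}. Put $f=1_A$, $\delta=\varepsilon/(4k)$, and $\eta=\delta^{C_1}$, where $C_1$ is much larger than the constant $C$ of Theorem \ref{inverse}. Take
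\begin{equation*}
Q=\lfloor1/\eta\rfloor!,\qquad J=\lceil1/\eta\rceil,\qquad\ell=kJ+1,\qquad T=J\ell.
\end{equation*}

We first find a long run of scales across which the energy of $f$ is almost constant. Write $U_{i,t}=U_{G_i[t]}$, and let $u_{i,t}$ be its Fourier multiplier on $X$. By Lemma \ref{scaleprops}, $u_{i,a}u_{i,a+\ell}=u_{i,a+\ell}+O(\eta)$. Hence
\begin{equation*}
|u_{i,a}|^2\left(1-|u_{i,a+\ell}|^2\right)^2\le|u_{i,a}|^2-|u_{i,a+\ell}|^2+O(\eta),
\end{equation*}
and Plancherel's identity gives
\begin{equation*}
\left\|U_{i,a}\left(f-U_{i,a+\ell}^*U_{i,a+\ell}f\right)\right\|_2^2\le\|U_{i,a}f\|_2^2-\|U_{i,a+\ell}f\|_2^2+O(\eta).
\end{equation*}
Sum over $i$ and average over $a=0,\ell,\ldots,(J-1)\ell$. The right side telescopes. So there is an $a$ for which the functions $F_i:=U_{i,a+\ell}^*U_{i,a+\ell}f$ satisfy
\begin{equation}\label{smallenergy}
\|U_{i,a}(f-F_i)\|_2^2=O(\eta)<\delta^C\qquad(1\le i\le k).
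\end{equation}

Next we choose a scale within this run. For each $t$,
\begin{multline*}
\Lambda_t(f,\ldots,f)-\Lambda_t(f,F_1,\ldots,F_k)\\
=\sum_{1\le i\le k}\Lambda_t(f,F_1,\ldots,F_{i-1},f-F_i,f,\ldots,f).
\end{multline*}
All the functions here are $1$-bounded. By Theorem \ref{inverse} and \eqref{smallenergy}, the $i$-th summand has modulus at least $\delta$ for fewer than $J$ values of $t$ in the range $a<t<a+\ell$. This range has $kJ$ elements, so it contains a $t$ for which all $k$ summands have modulus less than $\delta$. For this $t$ and all $r\in R_t$, Lemma \ref{scaleprops} gives $F_i(x+\bs{p}_i(r))=F_i(x)+O(\eta)$. By Lemma \ref{holder},
\begin{equation*}
\Lambda_t(f,\ldots,f)\ge\mu_A^{k+1}-k\delta-O(\eta)\ge\mu_A^{k+1}-\varepsilon/2.
\end{equation*}
Some single $r\in R_t$ therefore attains this lower bound in $X$.

It remains to return to the integers. Since $t<T$, we have $r\ge Q$, so $r$ is large enough that $\bs{0},\bs{P}_1(r),\ldots,\bs{P}_k(r)$ are distinct. Both $T$ and $\log Q$ are at most $\varepsilon^{-O(1)}$. Hence $r\le\exp\exp(\varepsilon^{-O(1)})$ in the general case, and $r\le\exp(\varepsilon^{-O(1)})$ in the monomial case. The proportion of $\bs{x}$ for which the configuration leaves the box is $O(r^d/\min_lN_l)$. Under our assumption on the $N_l$ this is at most $\varepsilon/2$.
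\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{popular} with $\varepsilon=(\log\log N)^{-1/C}$, or with $\varepsilon=(\log N)^{-1/C}$ if the maps are separated. Since $A$ contains no configuration, $\mu_A^{k+1}\le\varepsilon$.
\end{proof}

\section{A multiscale degree-lowering argument}\label{lowering}

We prove Theorem \ref{inverse} by induction. The inductive statement allows some functions to have prescribed invariances, and others to be replaced by phases.

\begin{defn}\label{types}
A \emph{type} consists of disjoint sets $\cF,\cE\subset[k]$ and an admissible subgroup $K_i\le\Z^m$ for each $i\in\cF$. Its \emph{complexity} is
\begin{equation*}
|\cE|+\sum_{i\in\cF}\left(m+2-\operatorname{rank}K_i\right).
\end{equation*}
A \emph{datum} consists of $1$-bounded functions $f_i:X\to\mathbb{C}$ for $i\in\{0\}\cup\cF\cup\cE$, and arbitrary maps $\alpha_i:X\to\mathbb{T}^{I_i}$ for $i\in\cE$. For $\bs{y}\in G_i$ put
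\begin{equation*}
w_i(x,\bs{y}):=\begin{cases}f_i(x+\bs{y}),&i\in\cF,\\ f_i(x)e(\alpha_i(x)\cdot\bs{y}),&i\in\cE.\end{cases}
\end{equation*}
The average of the datum at scale $t$ is
\begin{equation*}
\Lambda_t:=\E_{x\in X}\E_{r\in R_t}f_0(x)\prod_{i\in\cF\cup\cE}w_i(x,\bs{p}_i(r)).
\end{equation*}
We say that a datum and a set $\cT\subset[T]$ satisfy \emph{hypothesis} $\mathrm{H}(\delta,\eta)$ for the given type if the following hold:
\begin{enumerate}[(i)]
\item $Q$ is a multiple of $\lfloor1/\eta\rfloor!$ and $|\cT|\ge1/\eta$;
\item $f_i$ is $\eta$-invariant under $K_i\cap B_{\max\cT}$ for each $i\in\cF$;
\item $|\Lambda_t|\ge\delta$ for all $t\in\cT$.
\end{enumerate}
\end{defn}

\begin{theorem}\label{inversephase}
For each type there is $C>0$ such that the following holds. If $\delta\in(0,1/2)$, $0<\eta\le\delta^C$, and $\mathrm{H}(\delta,\eta)$ is satisfied, then for all $i\in\cF\cup\cE$ and $0\le\tau<\min\cT$,
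\begin{equation*}
\E_x\left|\E_{\bs{y}\in G_i[\tau]}w_i(x,\bs{y})\right|^2\ge\delta^C.
\end{equation*}
\end{theorem}

Theorem \ref{inverse} is the case in which $\cF=[k]$ and all $K_i$ are trivial.

For the rest of this section, a quantity is \emph{large} if its modulus is at least $\delta^C$ for a constant $C$ depending only on the polynomials and the type. We always assume $\eta\le\delta^{C_0}$, where $C_0$ is sufficiently large in terms of these constants. Errors $O(\eta)$ then do not affect largeness, we have $1/Q\le\eta$, and every positive integer up to $\delta^{-C}$ divides $Q$. The hypothesis $\mathrm{H}(\delta,\eta)$ weakens as $\eta$ grows. So if a new datum has invariance errors $O(\eta)$, and its averages are large on a large proportion of $\cT$, we may apply earlier statements to it with $\eta^{1/2}$ in place of $\eta$. Only finitely many subgroups will arise from a given type.

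\subsection{Box norms and Weyl sums}

Let $H_1,\ldots,H_s\subset\Z^m$ be finite and nonempty. For $\bs{h}=(\bs{h}^0,\bs{h}^1)$ with $\bs{h}^0,\bs{h}^1\in H_1\times\cdots\times H_s$, put
\begin{equation*}
\Delta_{\bs{h}}f(x):=\prod_{\omega\in\{0,1\}^s}\cC^{|\omega|}f\left(x+\bs{h}_1^{\omega_1}+\cdots+\bs{h}_s^{\omega_s}\right).
\end{equation*}
When $s=0$ this is just $f$. On functions of $(x,\bs{y})$, the operator $\Delta_{\bs{h}}$ acts in $x$ only. Note that $\Delta_{\bs{h}}w_i$ is of the same kind as $w_i$, and that $\Delta_{\bs{h}}$ multiplies invariance errors by at most $2^s$. For $s\ge1$ define
\begin{equation*}
\cN(f;H_1,\ldots,H_s):=\E_{\bs{h}}\E_x\Delta_{\bs{h}}f(x).
\end{equation*}
This is the $2^s$-th power of a box norm. It is symmetric in the $H_l$, and it equals
\begin{equation}\label{boxid}
\E_{\bs{h}'}\|U_{H_s}\Delta_{\bs{h}'}f\|_2^2,
\end{equation}
where $\bs{h}'$ corresponds to $H_1,\ldots,H_{s-1}$. For $s\ge0$ and a finite nonempty $H\subset G_i$, define also
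\begin{equation*}
\cM(w_i;H_1,\ldots,H_s;H):=\E_{\bs{h}}\E_x\left|\E_{\bs{y}\in H}\Delta_{\bs{h}}w_i(x,\bs{y})\right|^2.
\end{equation*}
For $i\in\cF$ this equals $\cN(f_i;H_1,\ldots,H_s,H)$.

\begin{lemma}\label{mono}
Suppose that one of the sets in $\cN$ or $\cM$ is $O(\eta)$-invariant under a finite nonempty set $H'$, and that the functions are $1$-bounded. Then replacing this set by $H'$ decreases $\cN$ or $\cM$ by at most $O(\eta)$. In particular, this applies to replacing $K[t]$ by $K[t']$ with $t'<t$.
\end{lemma}

\begin{proof}
If $H$ is $O(\eta)$-invariant under $H'$ and $g$ is $1$-bounded, then $U_Hg=U_HU_{H'}g+O(\eta)$. So $\|U_Hg\|_2\le\|U_{H'}g\|_2+O(\eta)$. By \eqref{boxid} and symmetry, this proves the claim for $\cN$. For $s\ge1$, the quantity $\cM$ is the average over $\bs{y},\bs{y}'\in H$ of
\begin{equation*}
\cN\left(w_i(\cdot,\bs{y})\overline{w_i(\cdot,\bs{y}')};H_1,\ldots,H_s\right).
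\end{equation*}
So it only remains to consider the last set in $\cM$ when $i\in\cE$. There we use
$|\E_{\bs{y}\in H}e(\xi\cdot\bs{y})|\le|\E_{\bs{y}\in H'}e(\xi\cdot\bs{y})|+O(\eta)$,
which holds for every $\xi$ by the same reasoning.
\end{proof}

The next lemma is a version of the dual--difference interchange of \cite{PP24}.

\begin{lemma}\label{interchange}
Let $Y$ be a finite nonempty set, and let $\Psi=\E_\theta D_\theta$ be a convex combination of $1$-bounded functions on $X\times Y$. Suppose that
\begin{equation*}
\left|\E_{\bs{h}}\E_{x,y}\Delta_{\bs{h}}\Psi(x,y)\,u_{\bs{h}}(x,y)\right|\ge\delta
\end{equation*}
with $1$-bounded $u_{\bs{h}}$. Then
\begin{equation*}
\left|\E_{\bs{h}}\E_\theta\E_{x,y}\Delta_{\bs{h}}D_\theta(x,y)\,\tilde u_{\bs{h}}(x,y)\right|\ge\delta^{2^s},
\end{equation*}
where each $\tilde u_{\bs{h}}$ is a product of $2^s$ of the functions $u_{\bs{h}'}$ and their conjugates.
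\end{lemma}

\begin{proof}
We may assume $s\ge1$. Fix a value $\bs{c}$ of $\bs{h}^1$ for which the hypothesis holds. Every factor of $\Delta_{\bs{h}}\Psi$ with $\omega\ne0$ is independent of at least one $\bs{h}^0_l$. Expand the factor with $\omega=0$ as an average over $\theta$. For fixed $x,y,\theta$, put
\begin{equation*}
g(\bs{a})=D_\theta(x+\bs{a}_1+\cdots+\bs{a}_s,y)\,u_{(\bs{a},\bs{c})}(x,y).
\end{equation*}
One application of the Cauchy--Schwarz inequality for each $l$ removes the other factors. It bounds the $2^s$-th power of the modulus of the average over $\bs{h}^0$ by
\begin{equation*}
\E_{\bs{a}^0,\bs{a}^1}\prod_\omega\cC^{|\omega|}g(\bs{a}_1^{\omega_1},\ldots,\bs{a}_s^{\omega_s}).
\end{equation*}
Now average over $x,y,\theta$ and use Jensen's inequality.
\end{proof}

We need the following form of \cite[Theorem 1.6]{KKLb}.

\begin{lemma}\label{kkl}
Given $d,\ell,m\ge1$, there are $s_0\in\mathbb{N}$ and $C>0$ such that the following holds. Let $\bs{q}_1,\ldots,\bs{q}_\ell\in\Z[a]^m$ have degree at most $d$, and suppose that they and their pairwise differences are nonconstant. Let $\bs{\beta}_l$ be the leading coefficient of $\bs{q}_l$. Let $\delta\in(0,1/2)$ and $M\ge\delta^{-C}$, and suppose that $1$-bounded functions $g_l$ on $X$ satisfy
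\begin{equation*}
\Big|\E_x\E_{a\in[M]}g_0(x)\prod_{1\le l\le\ell}g_l(x+\bs{q}_l(a))\Big|\ge\delta.
\end{equation*}
Then $\cN(g_0;\ldots)\ge\delta^C$, where the list consists of the sets $\bs{\beta}_l\cdot[\pm M^{\deg\bs{q}_l}]$, each repeated $s_0$ times.
\end{lemma}

\begin{proof}
The cited theorem is this statement for functions on $\Z^m$ supported in $[N]^m$, with $\E_x$ replaced by $N^{-m}\sum_{\bs{x}}$. It requires only that $N\ge VM^d$, where $V$ bounds the coefficients, and its constants do not depend on $V$. Apply it to the functions $\bs{v}\mapsto g_l(x+\bs{v})1_{[N]^m}(\bs{v})$. For large $N$ they satisfy the hypothesis with $\delta/4$ for at least a proportion $\delta/4$ of the $x\in X$. Average the conclusion over $x$, using that box norms are nonnegative, and let $N\to\infty$.
\end{proof}

\begin{lemma}\label{weyl}
Let $t\ge1$ and $\xi\in\mathbb{T}^m$. If $\E_{r\in R_t}e(\sum_j\xi_jp_j(r))$ is large, then $\|\xi\cdot\bs{v}\|\le\eta$ for all $\bs{v}\in B_{t-1}$.
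\end{lemma}

\begin{proof}
Drop the index $t$ from $W_t,M_t,\rho_t$. Let $\bs{c}_a(\rho)\in\Z^m$ be the $a$-th Taylor coefficient of $(p_1,\ldots,p_m)$ at $\rho$. Weyl's inequality \cite[Lemma 1.1.16]{Tao12} gives a positive integer $q\le\delta^{-C}$ with
\begin{equation*}
\|qW^a\xi\cdot\bs{c}_a(\rho)\|\le\delta^{-C}M^{-a}\qquad(1\le a\le d).
\end{equation*}
In the monomial case this says $\|qW^{d_j}\xi_j\|\le\delta^{-C}M^{-d_j}$, and the claim follows from \eqref{Bmon} because $q\mid Q$.

In the general case, $\bs{c}_a(0)=\sum_{b\ge a}\binom{b}{a}(-\rho)^{b-a}\bs{c}_b(\rho)$. Hence $\|qW^d\xi\cdot\bs{c}_a(0)\|\lesssim\delta^{-C}W^{2d}/M$. Since $1,p_1,\ldots,p_m$ are linearly independent, the group generated by $\bs{c}_1(0),\ldots,\bs{c}_d(0)$ contains $c\Z^m$ for a fixed integer $c\ge1$. So $\|cqW^d\xi_j\|\lesssim\delta^{-C}M^{-9/10}$ for all $j$. As $cq\mid Q$, the claim follows from \eqref{Bgen}.
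\end{proof}

\subsection{Control in new directions}

Control of $f_i$ by a box norm is useless if one of its directions lies in $K_i$. The next lemma avoids such directions.

\begin{lemma}\label{pet}
Fix a type and an index $i\in\cF$ with $G_i\not\subset K_i$. There are admissible subgroups $L_1,\ldots,L_s$ with $s\ge1$, none of them contained in $K_i$, such that $\mathrm{H}(\delta,\eta)$ implies that $\cN(f_i;L_1[\tau],\ldots,L_s[\tau])$ is large for all $\tau<\min\cT$.
\end{lemma}

\begin{proof}
We use only the scale $t=\min\cT$, and write $W=W_t$, $M=M_t$.

\textbf{Step 1: eliminating the other functions.} Let $h=W(a-a')$ with $a,a'$ uniform in $[M/Q]$. For $1$-bounded $g$, van der Corput's inequality gives
\begin{equation*}
\left|\E_{r\in R_t}g(r)\right|^2\le\operatorname{Re}\,\E_h\E_{r\in R_t}g(r)\overline{g(r+h)}+O(1/Q).
\end{equation*}
Combined with the Cauchy--Schwarz inequality in the remaining variables, this defines a \emph{differencing step}. The step discards the factors independent of $r$, replaces each other factor $g(r)$ by $g(r)\overline{g(r+h)}$ with a new variable $h$, and preserves largeness.

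Apply $d+1$ differencing steps to $\Lambda_t$. This removes $f_0$ and all the factors indexed by $\cE$. Each remaining factor has the form $f_l(x+\bs{q}(r,h_1,h_2,\ldots))$ up to conjugation, with $l\in\cF$ and $\bs{q}$ a polynomial map. Call $\bs{q}$ \emph{special} if $l=i$, and \emph{auxiliary} otherwise.

While auxiliary polynomials remain, choose one of least degree in $r$, subtract it from $x$, and apply a differencing step. This is Bergelson's PET procedure \cite{Ber87}, run on the auxiliary polynomials alone. To see that it stops, count in each degree the distinct leading coefficients of the auxiliary polynomials, viewed as polynomials in $r$. The subtraction lowers this count in the degree of the chosen polynomial and leaves it unchanged in higher degrees. A differencing step does not change the counts in positive degrees. So the counts decrease lexicographically. After a number of steps depending only on the type, we find that
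\begin{equation}\label{onlyspecial}
\E_x\E_{z}\prod_{\omega\in\{0,1\}^u}\cC^{|\omega|}f_i(x+\bs{q}_\omega(z))
\end{equation}
is large, where $z=(r,h_1,\ldots,h_u)$.

\textbf{Step 2: the $\bs{q}_\omega$ are pairwise distinct modulo $K_i$.} We check this throughout the procedure. At each stage there is $j\in\{0\}\cup\cF$, $j\ne i$, with the following property: on setting all the $h$ variables to zero, every special polynomial becomes $\bs{p}_i-\bs{p}_j$, and every auxiliary one becomes $\bs{p}_l-\bs{p}_j$ for some $l\ne i$. This is clear by induction. The nonconstant coefficients of $\bs{p}_i-\bs{p}_j$ generate a subgroup of finite index in $G_i+G_j$. Since $\Z^m/K_i$ is torsion-free and $G_i\not\subset K_i$, they do not all lie in $K_i$. So every special polynomial depends on $r$ modulo $K_i$.

Subtracting a common polynomial preserves distinctness. A differencing step replaces each special $\bs{q}(r)$ by $\bs{q}(r)$ and $\bs{q}(r+h)$. These two are distinct modulo $K_i$ by what we just showed. Descendants of different special polynomials are distinct, as we see by setting $h=0$.

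\textbf{Step 3: restricting to a line.} Let $\pi:\Z^m\to\Z^m$ be a projection with kernel $K_i$. In the monomial case take the coordinate projection. Each $\bs{q}_\omega(z)$ is a bounded integer combination of values $\bs{p}_l(r')$ with $r'\equiv\rho_t\pmod W$ and $|r'|\lesssim WM$. Hence $\bs{q}_\omega(z)-\pi\bs{q}_\omega(z)\in K_i\cap B_t$, and we may replace $\bs{q}_\omega$ by $\pi\bs{q}_\omega$ in \eqref{onlyspecial} at a cost $O(\eta)$.

For $\omega\ne\omega'$, the polynomial $\pi(\bs{q}_\omega-\bs{q}_{\omega'})$ is nonzero by Step 2, and it vanishes when all the $h$ variables do. So it is nonconstant. Fix $\lambda\in\Z^{u+1}$ at which none of the top-degree homogeneous parts of these polynomials vanishes. Put $M'=M/Q^2$. For $a\in[M']$, translation by $Wa\lambda$ changes the distribution of $z$ by $O(1/Q)$ in total variation. So for some $z_0$,
\begin{equation*}
\E_x\E_{a\in[M']}\prod_\omega\cC^{|\omega|}f_i\big(x+\pi(\bs{q}_\omega-\bs{q}_0)(z_0+Wa\lambda)\big)
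\end{equation*}
is large. As polynomials in $a$, the shifts have nonconstant pairwise differences. For $\omega\ne0$ the shift has degree $d_\omega\in[d]$ and leading coefficient $W^{d_\omega}\bs{b}_\omega$, where $d_\omega$ and $\bs{b}_\omega$ depend only on the type. The vector $\bs{b}_\omega$ is nonzero and lies in the image of $\pi$, so $\bs{b}_\omega\notin K_i$. By Lemma \ref{kkl}, $\cN(f_i;\ldots)$ is large for a list made of copies of the sets
\begin{equation*}
H_\omega=W^{d_\omega}\bs{b}_\omega\cdot[\pm(M')^{d_\omega}].
\end{equation*}

Let $L_\omega$ be the smallest admissible subgroup containing $\bs{b}_\omega$. We claim that $H_\omega$ is $O(1/Q)$-invariant under $L_\omega\cap B_{t-1}$. In the general case this follows from \eqref{Bgen}. In the monomial case, the $j$-th coordinate of each $\bs{q}_\omega$ is homogeneous of degree $d_j$, and the $d_j$ are distinct. So $\bs{b}_\omega$ is a multiple of the single $\bs{e}_j$ with $d_j=d_\omega$, and the claim follows from \eqref{Bmon}. Lemma \ref{mono} now lets us replace each $H_\omega$ by $L_\omega[\tau]$.
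\end{proof}

\subsection{Passing control between indices}

Fix a type. For a list $\bs{L}=(L_1,\ldots,L_s)$ of admissible subgroups, write $\bs{L}[\tau]=(L_1[\tau],\ldots,L_s[\tau])$. We consider two statements, each of which concerns \emph{all} data of the given type.
\begin{itemize}
\item $\mathsf{A}(i,\bs{L})$, for $i\in\cF$: hypothesis $\mathrm{H}(\delta,\eta)$ implies that $\cN(f_i;\bs{L}[\tau])$ is large for all $\tau<\min\cT$.
\item $\mathsf{B}(i,\bs{L})$, for $i\in\cF\cup\cE$: hypothesis $\mathrm{H}(\delta,\eta)$ implies that $\cM(w_i;\bs{L}[\tau];G_i[\tau])$ is large for all $\tau<\min\cT$.
\end{itemize}
For $i\in\cF$, the statement $\mathsf{B}(i,\bs{L})$ is the same as $\mathsf{A}(i,(\bs{L},G_i))$. Theorem \ref{inversephase} asserts $\mathsf{B}(i,\emptyset)$ for all $i$.

\begin{proposition}\label{transfer}
Assume Theorem \ref{inversephase} for all types of smaller complexity. Let $i,j\in\cF\cup\cE$ be distinct, and let $\bs{L}$ be a possibly empty list. Then each of the following implies $\mathsf{B}(j,\bs{L})$.
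\begin{enumerate}[(a)]
\item $i\in\cF$, and $\mathsf{A}(i,(\bs{L},L))$ holds for an admissible $L\not\subset K_i$.
\item $i\in\cF$, and $\mathsf{A}(i,(\bs{L},G_i,G_i))$ holds.
\item $i\in\cE$, and $\mathsf{B}(i,\bs{L})$ holds.
\end{enumerate}
\end{proposition}

\begin{proof}
Take a datum and a set $\cT$ satisfying $\mathrm{H}(\delta,\eta)$. Put
\begin{equation*}
E_r(x)=f_0(x)\prod_{l\ne i}w_l(x,\bs{p}_l(r)),\qquad
D_r(x)=\begin{cases}E_r(x-\bs{p}_i(r)),&i\in\cF,\\ E_r(x)e(\alpha_i(x)\cdot\bs{p}_i(r)),&i\in\cE.\end{cases}
\end{equation*}
Then $\Lambda_t=\E_xf_i(x)\E_{r\in R_t}D_r(x)$.

\textbf{Step 1: a dual function from small scales that works at large scales.} Let $t^*=\max\cT$. Put $Z=K_i[t^*]$ if $i\in\cF$, and $Z=\{\bs{0}\}$ otherwise. Let $F_t=U_Z\E_{r\in R_t}D_r$. By the invariance of $f_i$, there are unimodular constants $c_t$ with
\begin{equation*}
c_t\,\E_xf_i(x)F_t(x)\ge\delta/2\qquad(t\in\cT).
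\end{equation*}
Let $n_0=\lceil8\delta^{-2}\rceil$. Choose subsets $\cT_1,\ldots,\cT_{n_0}$ of $\cT\setminus\{t^*\}$, each of size at least $|\cT|/(2n_0)$, with $\max\cT_a\le\min\cT_{a+1}-3$. Put $\Phi_a=\E_{t\in\cT_a}c_tF_t$. By the Cauchy--Schwarz inequality, $\|\E_a\Phi_a\|_2^2\ge\delta^2/4$. The diagonal terms contribute at most $\delta^2/8$, so there are $a<b$ with
\begin{equation*}
\left|\E_x\overline{\Phi_a(x)}\Phi_b(x)\right|\ge\delta^2/8.
\end{equation*}
Define
\begin{equation}\label{Psi}
\Psi(x):=U_{-Z}\Phi_a(x)=\E_{t\in\cT_a}\E_{r\in R_t}\E_{\bs{z},\bs{z}'\in Z}\,c_tD_r(x+\bs{z}-\bs{z}').
\end{equation}
If we replace $f_i$ by $\overline{\Psi}$ in the datum, its average at scale $t$ becomes $\E_x\overline{\Phi_a}F_t$. This is large for a large proportion of $t\in\cT_b$. When $i\in\cF$, the function $\Psi$ is $O(\eta)$-invariant under $K_i\cap B_{t^*-1}$. So the new datum satisfies the hypothesis for the same type, and the statement assumed in (a), (b), or (c) applies to it. We use it at the scale
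\begin{equation*}
\tau:=\min\cT_b-1,\qquad\text{noting that}\quad\max\cT_a\le\tau-2.
\end{equation*}

\textbf{Step 2: structure at the scale $\tau$.} From now on $\bs{h}$ corresponds to the list $\bs{L}[\tau]$. In each case we find a finite set $Y$, a function $\Psi^*$, and $1$-bounded functions $u_{\bs{h}}$ such that
\begin{equation}\label{corr}
\E_{\bs{h}}\E_{x\in X,\bs{y}\in Y}\Delta_{\bs{h}}\Psi^*(x,\bs{y})\,u_{\bs{h}}(x,\bs{y})\quad\text{is large}.
\end{equation}

In case (a), let $Y$ be a point and $\Psi^*=\Psi$. By \eqref{boxid} we may take
\begin{equation*}
u_{\bs{h}}=U_{-L[\tau]}U_{L[\tau]}\overline{\Delta_{\bs{h}}\Psi}.
\end{equation*}
This function is $O(\eta)$-invariant under both $L\cap B_{\tau-1}$ and $K_i\cap B_{\tau-1}$. By Lemma \ref{scaleprops}(iii), it is $O(\eta)$-invariant under $(K_i\vee L)\cap B_{\tau-2}$.

In case (b), let $H=G_i[\tau]$, $Y=H+H$, and $\Psi^*(x,\bs{y})=\Psi(x)$. For a $1$-bounded $g$, let $S_x$ be the matrix $(g(x+\bs{v}+\bs{v}')/|H|)_{\bs{v},\bs{v}'\in H}$. Its Hilbert--Schmidt norm is at most $1$. After a reflection, it is a compression of the convolution by $g(x+\cdot)1_Y/|H|$ on $\ell^2(G_i)$. Therefore
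\begin{equation*}
\cN(g;H,H)=\E_x\operatorname{tr}\big((S_xS_x^*)^2\big)\le\E_x\|S_x\|_{\mathrm{op}}\le2^m\,\E_x\max_\xi\left|\E_{\bs{y}\in Y}g(x+\bs{y})e(\xi\cdot\bs{y})\right|.
\end{equation*}
Apply this to $g=\Delta_{\bs{h}}\Psi$. Choose a maximizing $\xi$ for each $x$, and substitute $x-\bs{y}$ for $x$. We obtain \eqref{corr} with functions of the form
\begin{equation}\label{eigen}
u_{\bs{h}}(x,\bs{y})=\phi(x-\bs{y})\,e(\xi(x-\bs{y})\cdot\bs{y}),\qquad|\phi|=1,
\end{equation}
where $\phi$ and $\xi$ depend on $\bs{h}$.

In case (c), let $Y=G_i[\tau]$ and $\Psi^*(x,\bs{y})=\Psi(x)e(\alpha_i(x)\cdot\bs{y})$. Then \eqref{corr} holds with
\begin{equation*}
u_{\bs{h}}(x)=\overline{\E_{\bs{y}\in Y}\Delta_{\bs{h}}\Psi^*(x,\bs{y})},
\end{equation*}
which does not depend on $\bs{y}$.

In each case, the stated property of $u_{\bs{h}}$ is preserved by products of boundedly many factors, by conjugation, and by translation in $x$.

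\textbf{Step 3: returning to the small scales.} Put $D_r^*(x,\bs{y})=D_r(x)$ in cases (a) and (b), and $D_r^*(x,\bs{y})=D_r(x)e(\alpha_i(x)\cdot\bs{y})$ in case (c). Apply Lemma \ref{interchange} to \eqref{corr}, using \eqref{Psi}. Then fix $\bs{z},\bs{z}'$ for each $\bs{h}$ by the pigeonhole principle, and translate $x$. We conclude the following for a large proportion of the $\bs{h}$. There is a $1$-bounded function $u$ with the property found in Step 2, such that
\begin{equation}\label{newavg}
\E_{x,\bs{y}}\E_{r\in R_t}\Delta_{\bs{h}}D_r^*(x,\bs{y})\,u(x,\bs{y})
\end{equation}
is large for a large proportion of $t\in\cT_a$. The function $u$ does not depend on $t$. Fix such an $\bs{h}$, and note that
\begin{equation*}
\Delta_{\bs{h}}E_r(x)=\Delta_{\bs{h}}f_0(x)\prod_{l\ne i}\Delta_{\bs{h}}w_l(x,\bs{p}_l(r)).
\end{equation*}
We now recognize \eqref{newavg} as an average of smaller complexity.

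In case (a), it equals $\E_x\E_r\Delta_{\bs{h}}E_r(x)\,u(x+\bs{p}_i(r))$. Since $t\le\tau-2$, this belongs to the type in which $K_i$ is replaced by $K_i\vee L$, a group of larger rank.

In case (b), add $\bs{p}_i(r)$ to both $x$ and $\bs{y}$. This costs $O(\eta)$, because $Y$ is $O(\eta)$-invariant under $G_i\cap B_t$. By \eqref{eigen} the result is
\begin{equation*}
\E_{\bs{y}}\E_x\E_r\Delta_{\bs{h}}E_r(x)\,u(x,\bs{y})\,e(\xi(x-\bs{y})\cdot\bs{p}_i(r)).
\end{equation*}
By the pigeonhole principle, a single $\bs{y}$ makes the inner average large for a large proportion of $t\in\cT_a$. That average belongs to the type in which $i$ is moved from $\cF$ to $\cE$.

In case (c), write $\Delta_{\bs{h}}e(\alpha_i(x)\cdot\bs{y})=e(\beta(x)\cdot\bs{y})$. Then \eqref{newavg} equals
\begin{equation*}
\E_x\E_r\Delta_{\bs{h}}E_r(x)\,u(x)\,\E_{\bs{y}\in Y}e\big(\beta(x)\cdot(\bs{y}+\bs{p}_i(r))\big).
\end{equation*}
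Translating $\bs{y}$ removes $\bs{p}_i(r)$ at a cost $O(\eta)$. The last two factors then depend only on $x$, and we absorb them into $\Delta_{\bs{h}}f_0$. This gives the type in which $i$ is deleted from $\cE$.

In all three cases the complexity has dropped, and the $j$-th factor of the new datum is $\Delta_{\bs{h}}w_j$. By the assumed case of Theorem \ref{inversephase},
\begin{equation*}
\E_x\left|\E_{\bs{y}\in G_j[\tau']}\Delta_{\bs{h}}w_j(x,\bs{y})\right|^2
\end{equation*}
is large for every $\tau'<\min\cT$. Averaging over $\bs{h}$ shows that $\cM(w_j;\bs{L}[\tau];G_j[\tau'])$ is large. Finally, Lemma \ref{mono} replaces $\bs{L}[\tau]$ by $\bs{L}[\tau']$.
\end{proof}

\subsection{The induction}

\begin{proof}[Proof of Theorem \ref{inversephase}]
We induct on the complexity of the type, and first dispose of three cases.

Suppose that $\cF=\emptyset$. Fix $i\in\cE$ and $t=\min\cT$. Let $X'$ be the set of $x$ with
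\begin{equation*}
\Big|\E_{r\in R_t}e\Big(\sum_{l\in\cE}\alpha_l(x)\cdot\bs{p}_l(r)\Big)\Big|\ge\delta/2.
\end{equation*}
Then $\E_x|f_i(x)|1_{X'}(x)\ge\delta/2$. For $x\in X'$, Lemma \ref{weyl} gives $e(\alpha_i(x)\cdot\bs{y})=1+O(\eta)$ for all $\bs{y}\in G_i[\tau]$. The conclusion follows.

Suppose that $\cF=\{i\}$ and $\cE=\emptyset$. Then $\|\E_{r\in R_t}f_i(\cdot+\bs{p}_i(r))\|_2\ge\delta$ for $t=\min\cT$. By Plancherel's identity, at least $\delta^2/2$ of $\|f_i\|_2^2$ is carried by the characters $\chi$ of $X$ with $|\E_{r\in R_t}\chi(\bs{p}_i(r))|\ge\delta/2$. By Lemma \ref{weyl}, such characters equal $1+O(\eta)$ on $G_i[\tau]$. So $\|U_{G_i[\tau]}f_i\|_2^2$ is large.

Suppose that $G_i\subset K_i$ for some $i\in\cF$. Then $f_i(x+\bs{y})=f_i(x)+O(\eta)$ for $\bs{y}\in G_i[\tau]$ and for $\bs{y}\in\bs{p}_i(R_t)$, $t\in\cT$. The conclusion for $i$ holds because $\|f_i\|_2\ge\delta$. For the other indices, absorb $f_i$ into $f_0$ and use the inductive hypothesis.

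In the remaining case there are distinct indices $i\in\cF$ and $j\in\cF\cup\cE$, and $G_l\not\subset K_l$ for all $l\in\cF$. Parts (a) and (c) of Proposition \ref{transfer}, with $L=G_l$ in part (a), then show that
\begin{equation}\label{allsame}
\text{if $\mathsf{B}(l,\bs{L})$ holds for one index $l$, it holds for every index.}
\end{equation}
Passing from $i$ to $j$ by Proposition \ref{transfer}, and back to $i$ by \eqref{allsame}, we obtain
\begin{align}
\mathsf{A}(i,(\bs{L},L))&\implies\mathsf{A}(i,(\bs{L},G_i))\qquad\text{if }L\not\subset K_i,\label{smooth}\\
\mathsf{A}(i,(\bs{L},G_i,G_i))&\implies\mathsf{A}(i,(\bs{L},G_i)).\label{lower}
\end{align}
Lemma \ref{pet} gives $\mathsf{A}(i,(L_1,\ldots,L_s))$ with no $L_l$ contained in $K_i$. The order of the list is immaterial, so $s$ applications of \eqref{smooth} replace every entry by $G_i$. Then $s-1$ applications of \eqref{lower} give $\mathsf{A}(i,(G_i))$, which is $\mathsf{B}(i,\emptyset)$. By \eqref{allsame}, $\mathsf{B}(l,\emptyset)$ holds for every $l\in\cF\cup\cE$.
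\end{proof}

\appendix
\section{Further directions}\label{further}

The main question left open is whether the bound $(\log N)^{-c}$ holds in the general case of Theorem \ref{main}. A natural route is a version of Theorem \ref{inverse} at a single scale $r\in[M]$. Such a version would contain the following statement: if each $g_j$ is nearly constant along $\bs{e}_j$ on intervals of length $M$, then
\begin{equation*}
\E_x\E_{r\in[M]}\,g_0(x)\,e(\alpha p_1(r))\prod_{2\le j\le m}g_j(x+p_j(r)\bs{e}_j)
\end{equation*}
is small unless $\alpha$ is close to a rational with small denominator. We have not been able to prove this. The argument of Section \ref{lowering} avoids it by moving to a smaller scale.

Going substantially beyond $(\log N)^{-c}$ would require progress on the linear multidimensional Szemer\'{e}di theorem. Let $\gamma_n(q)$ be the largest density of a subset of $(\Z/q\Z)^n$ with no corner $\bs{x},\bs{x}+a\bs{e}_1,\ldots,\bs{x}+a\bs{e}_n$, $a\ne0$.

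\begin{proposition}\label{barrier}
Let $\bs{P}_i(r)=(r+2r^{i+1})\bs{e}_i$ for $1\le i\le n$, and let $N=2^{2^T-1}$. There is a subset of $[N]^n$ of density $\prod_{0\le t<T}\gamma_n(2^{2^t})$ containing no configuration \eqref{config}.
\end{proposition}

\begin{proof}
We work in $\{0,\ldots,N-1\}^n$. For $0\le t<T$, the binary digits of $\bs{x}$ in positions $2^t-1,\ldots,2^{t+1}-2$ form a point of $(\Z/2^{2^t}\Z)^n$, which we call the $t$-th block of $\bs{x}$. Fix a largest corner-free subset of each of these groups. Let $A$ consist of the $\bs{x}$ whose blocks all lie in the chosen subsets. It has the stated density.

Suppose that $A$ contains a configuration, and let $2^j$ be the largest power of $2$ dividing $r$. Then $r+2r^{i+1}\equiv r\pmod{2^{2j+1}}$. These numbers are nonzero and have absolute value less than $N$, so $j\le2^T-2$. Choose $t<T$ with $2^t-1\le j\le2^{t+1}-2$. Since $2j+1\ge2^{t+1}-1$, the $t$-th blocks of the configuration form a corner with difference $r/2^{2^t-1}$. This difference is nonzero modulo $2^{2^t}$, a contradiction.
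\end{proof}

For $n\ge2$, Behrend's construction \cite{Beh46} gives $\gamma_n(q)\ge\exp(-C\sqrt{\log q})$. So this block independent family is avoided by sets of density $\exp(-C\sqrt{\log N})$, and the power saving of \cite{HS26} does not carry over to the integers. In the other direction, a density bound $\exp(-(\log\log N)^{1+\kappa})$ for this family, with $\kappa>0$, would give $\gamma_n(q)\le\exp(-c(\log\log q)^{\kappa})$ for infinitely many $q$. We know of no such bound for $n\ge3$.

\end{document}
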